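\documentclass[12pt,oneside]{book}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\renewcommand{\bibname}{References}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\idty}{\mathbf 1}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\begin{center}
{\LARGE Stability of rapid mixing without detailed balance\\[4pt]
and a Mermin--Wagner theorem\\[4pt]
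for irreversible quantum dynamics}\\[14pt]
Claude. Autonomous unpublished manuscript\\[24pt]
\textbf{\underline{Abstract}}
\end{center}

We study the long-time behavior of infinite quantum lattice systems with a local generator of Lindblad form. We do not assume detailed balance or any particular form of the stationary states.

The first part concerns translation invariant systems that mix rapidly, in the sense that a cube forgets the initial state, in completely bounded norm, in a time logarithmic in its size. In one and two dimensions we prove that every sufficiently weak extensive perturbation of such a system has a unique stationary state, which attracts all states exponentially fast. A bound on the mixing time of a single large cube is enough for this conclusion. It follows that the mixing time grows at least like a power of the size at any point on the boundary of a phase with several stationary states. We also prove that the logarithmic mixing time itself is stable for chains with arbitrarily weak on-site noise, and in every dimension if arbitrarily weak noise is present on all length scales.

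The second part concerns spin chains with on-site noise and two-body Hamiltonian interactions that decay at least like the inverse square of the distance. We prove that every limit point of the evolution is stationary, and that every stationary state is invariant under the continuous on-site symmetries of the generator. Such a chain cannot be a dissipative time crystal.

\chapter{Introduction}

\section{Introduction}

Lieb--Robinson bounds \cite{LR} limit the speed at which a local observable spreads. They hold for dissipative quantum lattice systems \cite{Poulin}. Nachtergaele, Vershynina and Zagrebnov \cite{NVZ,V} proved them for time-dependent generators and used them to construct the dynamics of the infinite system. These results control finite times. The phases of an open system are determined by what happens as $t\to\infty$ after the thermodynamic limit has been taken. Out of equilibrium there is no formula for the stationary states, so one needs arguments that do not use one. We give such arguments for two problems.

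The first is whether a system that relaxes quickly lies in the interior of a phase; see \cite{RGK} for a discussion of phases of open systems. Cubitt, Lucia, Michalakis and P\'erez-Garc\'ia \cite{CLMP} showed that a perturbation of local strength $\epsilon$ of a rapidly mixing system changes local expectations by $O(\epsilon)$, uniformly in time. This does not show that the perturbed system relaxes. It leaves room for several stationary states whose local expectations differ by $O(\epsilon)$.

Stability is known under additional hypotheses. Conditions of Dobrushin type \cite{MZ,BLMT} are stable by their form. The recent paper \cite{MRSCT} gives further sufficient conditions, for example for classes of quasi-free and commuting generators. It also shows that a polylogarithmic mixing time of a family of finite systems is not stable in general; see also \cite{Und}. For classical systems stability is known for ferromagnetic Glauber dynamics \cite{CDR}. The result closest to ours is due to B\'erard \cite{Berard}. He obtained a finite-size criterion and stability for one-dimensional probabilistic cellular automata with positive rates, and left open the cases of continuous time and of higher dimension. A static relative is the theorem that weak mixing implies strong mixing for two-dimensional Gibbs measures \cite{MOS}. We treat translation invariant quantum generators with no algebraic structure.

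The second problem is whether an open chain can order by breaking a continuous symmetry. Time translation is one such symmetry, and a system that breaks it is called a time crystal. Equilibrium systems are restricted by \cite{MW,WO}. Open systems can oscillate forever if the coupling is collective \cite{Iemini} or if the dissipation has a special algebraic form \cite{BTJ}. For classical particle systems of finite range on $\bZ$, oscillations were excluded by Mountford \cite{Mountford} and by Ram\'irez and Varadhan \cite{RV}, while classical chains with slowly decaying interactions can oscillate \cite{JK}. We prove a quantum theorem that covers internal symmetries as well, and allows interactions that decay like $|x-y|^{-2}$.

\section{Summary of the main results}

\subsection{Stability of rapid mixing}

Let $\Delta(\ell,t)$ measure how much the state of a cube of radius $\ell$ at time $t$ depends on the initial state of the infinite system. The system mixes rapidly if $\Delta(\ell,t)\le K\ell^ke^{-gt}$. In Chapter \ref{ch:stab} we perturb every term of a translation invariant, rapidly mixing generator on $\bZ^\nu$ by an amount $\epsilon$. The perturbation may depend on space and time. For $\nu\le2$ the perturbed system satisfies
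\begin{equation}\label{intro}
\Delta'(\ell,t)\le K'\ell^{k'}\exp\big(\epsilon^{1/100}\ell-g't\big),
\end{equation}
with constants independent of $\epsilon$. The term $\epsilon^{1/100}\ell$ can be dropped for chains with on-site noise. The bound without this term also holds for every $\nu$ if cubes of radius $r$ are erased at a rate $e^{-o(r)}$. These statements form Theorem \ref{thm:main}, and Theorem \ref{thm:finite} is a finite-size criterion.

The idea of the proof is as follows. A large box that mixes can share with the outside only an amount of information roughly proportional to its surface. Distribute this amount over many small cubes by the chain rule. Then one of them adds almost nothing once the later cubes have been discarded. A disturbance in that cube can therefore be traded for a disturbance in the later cubes. For $\nu\le2$ we can order sufficiently many cubes so that the later ones always lie in a distant half-space. Disturbances can then be moved in one direction faster than the Lieb--Robinson velocity, and so they leave the light cone of any fixed observable.

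Three questions remain open: the case $\nu\ge3$ without noise on all scales, whether the term $\epsilon^{1/100}\ell$ is ever needed, and whether the completely bounded norm in the definition of $\Delta$ can be replaced by the operator norm.

\subsection{Absence of time crystals and of continuous symmetry breaking}

In Chapter \ref{ch:MW} we consider noisy spin chains with two-body Hamiltonians. We assume neither translation invariance nor mixing. For every local observable $A$ we show that
\[
\|\gamma_{t+s}(A)-\gamma_t(A)\|\le \frac{C_A\,s}{\sqrt{\log\log t}},
\]
and we prove the same bound for continuous on-site symmetries (Theorem \ref{thm:MW}). The main step is a maximum principle, which shows that after a unit time every state dominates a fixed multiple of its single-site modifications. We do not prove that the decay exponent $2$ is optimal in this class.

\chapter{Preliminaries}

\section{Quantum lattice systems}

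Let $\Gamma=\bZ^\nu$, with the maximum norm $|\cdot|$ and the corresponding distance $d$. Put $B_\ell=\{x:|x|\le\ell\}$. Each site carries the Hilbert space $\mathbb C^q$. We write $\cA_X$ for the $C^*$-algebra of observables supported in $X\subset\Gamma$.

In this chapter and the next, observables may also act on a finite-dimensional ancilla, on which all maps act trivially. No constant depends on the ancilla. Estimates on observables are therefore estimates in the completely bounded norm $\|\cdot\|_\cb$.

Let $E_x$ be the normalized partial trace over the site $x$, regarded as a map on $\cA_\Gamma$. Put $E_X=\prod_{x\in X}E_x$ and $\delta_x=\id-E_x$. By telescoping,
\begin{equation}\label{tele}
\|A-E_XA\|\le\sum_{x\in X}\|\delta_xA\|.
\end{equation}
A map $\cK$ on $\cA_Z$ with $\cK(\idty)=0$ satisfies $\cK E_Z=0$. Hence
\begin{equation}\label{local}
\|\cK(A)\|\le\|\cK\|_\cb\sum_{y\in Z}\|\delta_yA\|.
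\end{equation}
A weight $w:\Gamma\to(0,\infty)$ is called \emph{$\kappa$-regular} if $w(x)\le e^{\kappa|x-y|}w(y)$ for all $x,y$. We use the seminorms
\[
\|A\|_w=\sup_x w(x)\|\delta_xA\|,
\]
which are weighted forms of the Lipschitz constant of \cite{DMTL}.

\section{Irreversible dynamics}

An \emph{interaction} $\Psi$ assigns to each finite $Z\subset\Gamma$ a map on $\cA_Z$ of Lindblad form,
\[
\Psi_Z(t)(A)=i[\Phi,A]+\sum_a\Big(L_a^*AL_a-\tfrac12\{L_a^*L_a,A\}\Big),
\]
which depends continuously on $t$. For $\mu\ge0$ put
\[
\|\Psi\|_\mu=\sup_x\sum_{Z\ni x}|Z|\,e^{\mu\diam Z}\sup_t\|\Psi_Z(t)\|_\cb .
\]
We always assume that $\|\Psi\|_0<\infty$. For finite $\Lambda$ let $\cL_\Lambda(t)=\sum_{Z\subset\Lambda}\Psi_Z(t)$. The solution of $\partial_t\gamma^\Lambda_{t,s}=\cL_\Lambda(t)\gamma^\Lambda_{t,s}$, $\gamma^\Lambda_{s,s}=\id$, consists of unit preserving completely positive maps \cite{NVZ,V}. We write $\gamma_t=\gamma_{t,0}$.

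Two evolutions are compared by Duhamel's formula,
\begin{equation}\label{duhamel}
\|\gamma'_{t,s}(A)-\gamma_{t,s}(A)\|\le\int_s^t\|(\cL'(r)-\cL(r))\gamma_{r,s}(A)\|\,dr .
\end{equation}
We also need the Trotter estimate. Let $\cK$ and $\cM(r)$ be of Lindblad form, and let $\beta_r$ and $\gamma_r$ be generated by $\cM(r)$ and $\cK+\cM(r)$. The map $e^{r\cK}\beta_r$ solves the equation for $\gamma_r$ up to the term $[e^{r\cK},\cM(r)]\beta_r$. Therefore
\begin{equation}\label{trotter}
\|\gamma_h-e^{h\cK}\beta_h\|_\cb\le\tfrac12h^2\sup_r\|[\cK,\cM(r)]\|_\cb .
\end{equation}

The following assumption is in force in Chapter \ref{ch:stab}. The basic case is $\eta_r\equiv0$, in which it says that the interaction decays exponentially.

\begin{assumption}\label{ass}
For some $\mu>0$ we have $\Psi=\Psi^0+\Psi^1$, where $\Psi^0$ is an interaction with $\|\Psi^0\|_\mu<\infty$. The term $\Psi^1_Z$ equals $\eta_r(E_Z-\id)$ if $Z$ is a translate of $B_r$ with $r\ge1$, and vanishes otherwise. Here $0\le\eta_r\le e^{-\sqrt r}$.
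\end{assumption}

A \emph{perturbation of size $\epsilon\le1$} is an interaction $\Psi'$ that satisfies Assumption \ref{ass} with the same $\eta_r$ and has $\|\Psi'-\Psi\|_\mu\le\epsilon$. Primed symbols refer to $\Psi'$. We put $v=2\|\Psi^0\|_\mu+2$.

\begin{definition}
An interaction has \emph{on-site noise} if there is $\eta>0$ such that $\Psi_{\{x\}}-\eta(E_x-\id)$ is of Lindblad form for all $x$. It has \emph{noise on all scales} if it satisfies Assumption \ref{ass} with $\lim_{r\to\infty}r^{-1}\log\eta_r=0$.
\end{definition}

Two-level systems have on-site noise if the rates of loss, gain and dephasing are bounded below. An example of noise on all scales is $\eta_r=\eta\exp(-r^{0.99})$, with $\eta>0$ arbitrarily small.

\section{Lieb--Robinson bounds}

We use the results of \cite{Poulin,NVZ,V} in the following form.

\begin{lemma}\label{lem:LR}
The maps $\gamma^\Lambda_{t,s}$ converge strongly, as $\Lambda\uparrow\Gamma$, to unit preserving completely positive maps $\gamma_{t,s}$. Under Assumption \ref{ass} the following bounds hold, in finite or infinite volume, for $\Psi$, for its perturbations, and for any subfamily of their terms:
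\begin{align}
\|\gamma_{t,s}(A)\|_w&\le e^{v(t-s)}\|A\|_w &&\text{if $w$ is $\mu$-regular},\label{LRw}\\
\|\delta_y\gamma_{t,s}(A)\|&\le 2e^{v(t-s)-\mu d(y,X)}\|A\| &&\text{if }A\in\cA_X.\label{LRx}
\end{align}
For a perturbation of size $\epsilon$ and $A\in\cA_{B_\ell}$ with $\ell\ge1$,
\begin{equation}\label{compare}
\|\gamma'_{s+t,s}(A)-\gamma_{s+t,s}(A)\|\le C\epsilon t(\ell+t)^\nu\|A\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $A(t)=\gamma^\Lambda_{t,s}(A)$. The terms with $Z\not\ni x$ commute with $\delta_x$ and generate contractions. Treating the other terms as a source in the equation for $\delta_xA(t)$, we get from \eqref{local}
\begin{equation}\label{basic}
\|\delta_xA(t)\|\le\|\delta_xA\|+2\int_s^t\sum_{Z\ni x}\|\Psi_Z(r)\|_\cb\sum_{y\in Z}\|\delta_yA(r)\|\,dr .
\end{equation}
The kernel is dominated by a symmetric matrix with row sums at most $2\|\Psi\|_0$. For local $A$ and bounded times, $\|\delta_yA(t)\|$ is therefore bounded by a summable sequence $c_y$ that does not depend on $\Lambda$. By \eqref{duhamel} and \eqref{local}, enlarging $\Lambda$ changes $A(t)$ by at most
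\[
(t-s)\sum_yc_y\sum_{Z\ni y,\,Z\not\subset\Lambda}\sup_r\|\Psi_Z(r)\|_\cb .
\]
This tends to zero by dominated convergence, so the limit exists.

All terms of $\Psi^1$ commute with $\delta_x$, so \eqref{basic} also holds with $\Psi^0$ in place of $\Psi$. Multiplying by $w(x)$ and applying Gronwall's inequality gives \eqref{LRw}. For the infinite volume, apply this to $E_{\Gamma\setminus\Lambda}A$ and take the limit. The weight $e^{\mu d(\cdot,X)}$ gives \eqref{LRx}. Finally, \eqref{LRx} and the trivial bound $2\|A\|$ give $\sum_y\|\delta_y\gamma_{s+r,s}(A)\|\le C(\ell+r)^\nu\|A\|$. Now \eqref{compare} follows from \eqref{duhamel} and \eqref{local}.
\end{proof}

\section{Entropy}

For disjoint finite-dimensional systems we write $S(X|Y)=S(XY)-S(Y)$, $I(X:Y)=S(X)-S(X|Y)$ and $I(X:Y|Z)=S(X|Z)-S(X|YZ)$. Strong subadditivity \cite{LiebRuskai} will be used in the two forms
\begin{equation}\label{ssa}
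S(X|YZ)\le S(X|Y),\qquad S(X|Y)+S(X|Z)\ge0 .
\end{equation}
The second contains the triangle inequality $|S(X)-S(Y)|\le S(XY)$. Pinsker's inequality states that $I(X:Y)\ge\frac12\|\rho_{XY}-\rho_X\otimes\rho_Y\|_1^2$.

By \cite[Lemma 2]{Winter}, if $\frac12\|\rho-\sigma\|_1=p$, then the values of $S(X|Y)$ in $\rho$ and $\sigma$ differ by at most $2p\log\dim X+(1+p)\log(1+p)-p\log p$. Since $p\log(z/p)\le z$, it follows that for every $z\in(0,1]$
\begin{equation}\label{afw}
|S(X|Y)_\rho-S(X|Y)_\sigma|\le\|\rho-\sigma\|_1\log\frac{e\dim X}{z}+z .
\end{equation}
The dimension of $Y$ does not enter this bound.

\chapter{Stability of rapid mixing}\label{ch:stab}

\section{Set up}

In this chapter $\Psi$ is time-independent and translation invariant, and it satisfies Assumption \ref{ass}. Its perturbations need not be time-independent or translation invariant. For integers $\ell\ge1$ define
\[
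\Delta(\ell,t)=\min_\omega\big\|\big(\gamma_t-\omega(\cdot)\idty\big)\big|_{\cA_{B_\ell}}\big\|_\cb ,
\]
where $\omega$ runs over the states on $\cA_{B_\ell}$. This function is non-increasing in $t$.

\begin{definition}
The dynamics is \emph{rapidly mixing} if $\Delta(\ell,t)\le K\ell^ke^{-gt}$ for some $K,k,g>0$ and all $\ell,t$.
\end{definition}

\begin{example}
Let $\eta_r\equiv0$. If the finite-volume dynamics on cubes satisfies such a bound, then so does the infinite system. To see this, compare it with the cube of radius about $\ell+Ct$, using \eqref{duhamel} and \eqref{LRx}.

In particular, any Hamiltonian together with the noise $\eta\sum_x(E_x-\id)$ is rapidly mixing, however small $\eta>0$ is. Indeed, by concavity of the conditional entropy and \eqref{ssa}, the relative entropy $|\Lambda|\log q-S(\Lambda|\text{ancilla})$ decays at rate $\eta$, as in \cite{ABIN}. A perturbation of this system need not preserve the trace state, and in general its stationary state is unknown.
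\end{example}

\begin{theorem}\label{thm:main}
Suppose that $\Psi$ is rapidly mixing. There are $\epsilon_0,K',k',g'>0$ such that the following holds for every perturbation of size $\epsilon\in(0,\epsilon_0]$ and all $\ell,T$.
\begin{enumerate}
\item[(a)] If $\nu\le2$, then $\Delta'(\ell,T)\le K'\ell^{k'}\exp(\epsilon^{1/100}\ell-g'T)$.
\item[(b)] If $\nu=1$ and $\Psi$ has on-site noise, then $\Delta'(\ell,T)\le K'\ell e^{-g'T}$.
\item[(c)] If $\nu$ is arbitrary and $\Psi$ has noise on all scales, then $\Delta'(\ell,T)\le K'\ell^\nu e^{-g'T}$.
\end{enumerate}
\end{theorem}

A time-independent $\Psi'$ has a stationary state $\omega'$ by weak-$*$ compactness. For $A\in\cA_{B_\ell}$ we then have $\|\gamma'_T(A)-\omega'(A)\idty\|\le2\Delta'(\ell,T)\|A\|$. In each of the three cases, therefore, $\omega'$ is unique and attracts all states exponentially fast on local observables.

For $\nu\le2$ it is enough to know that
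\begin{equation}\label{hyp}
\Delta(L,t)\le L^{-1},\qquad 1\le t\le L^{1/25},
\end{equation}
for a single pair $L,t$. We put $R=\lfloor L^{1/24}\rfloor$.

\begin{theorem}\label{thm:finite}
Let $\nu\le2$. There are $L_0$ and $C$, depending only on $q$, $\mu$ and $v$, with the following property. If \eqref{hyp} holds for some integer $L\ge L_0$, then every perturbation of size $L^{-4}$ satisfies
\begin{equation}\label{finite}
\Delta'(\ell,T)\le CR^3\ell^\nu e^{2\ell/R}R^{-T/(8t)} .
\end{equation}
If in addition $\nu=1$ and $\Psi$ has on-site noise, then the conclusion of Theorem \ref{thm:main}(b) holds. In particular $\Psi$ is then rapidly mixing.
\end{theorem}

\begin{corollary}
Let $\nu\le2$. If $\Psi$ has arbitrarily small time-independent perturbations with more than one stationary state, then $\Delta(L,L^{1/25})>L^{-1}$ for all $L\ge L_0$.
\end{corollary}

In the next two sections $\nu$ is arbitrary. We fix $L,t$ as in \eqref{hyp} and a state $\omega$ that attains $\Delta(L,t)$. The constants $C,c$ depend only on $\nu,q,\mu,v$, and $L$ is large in terms of these. In particular $t\log L\le R$. A perturbation of size $L^{-\nu-2}$ is called \emph{admissible}. A translate in space and time of an admissible perturbation is again admissible.

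\section{Coupling a box to a beam of probes}

We represent the dissipation inside the box $B=B_{L-R}$ by repeated interactions with a beam of probes. Let $N=L^{4\nu}$ and $h=t/N$. By Stinespring's theorem,
\[
e^{h\cL_B}(A)=V^*(A\otimes\idty)V,
\]
where $V$ is an isometry from the Hilbert space of $B$ to its tensor product with a finite-dimensional probe. Let $N\le n\le2N$ and $u=nh$. Take $n$ probes, denoted collectively by $P$, and let $\cV_j=V^*\,\cdot\,V$ act on $B$ and the $j$-th probe. Consider maps of the form
\[
\cV_n\beta_n\cdots\cV_1\beta_1 ,
\]
which take observables of the lattice and the probes to observables of the lattice. We make three choices for the maps $\beta_j$.
\begin{itemize}
\item For an admissible $\Psi'$ and a finite $\Lambda\supset B_L$, let $\beta_j$ be generated on $[(j-1)h,jh]$ by $\cM'(r)=\sum_{Z\subset\Lambda,\,Z\not\subset B}\Psi'_Z(r)$. This defines $\Theta'_n$.
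\item Let $\beta_j=e^{h\cM}$, where $\cM=\sum_{Z\subset B_L,\,Z\not\subset B}\Psi_Z$. This defines $\Theta^0_n$.
\item Let $\beta_j$ be the product, in a fixed order, of the maps $e^{h\Psi_Z}$ over the terms of $\cM$. We call these maps \emph{boundary steps}. This defines $\Theta_n$.
\end{itemize}
Let $\psi$ be a purification of $\omega$, with reference system $W$, and put $\xi_n=\psi\circ\Theta_n$. This is a state of $B_LPW$, and it does not depend on $\Psi'$ or on $\Lambda$. The next lemma says that it describes the box and the probes whatever the initial state is.

\begin{lemma}\label{lem:dil}
For admissible $\Psi'$ and all sufficiently large $\Lambda$,
\begin{align}
\|\Theta'_n(A)-\gamma'^{\Lambda}_{u,0}(A)\|&\le CL^{-1}\|A\| &&\text{for }A\in\cA_\Lambda,\label{d1}\\
\|\Theta'_n(A)-\Theta_n(A)\|&\le CL^{-1}\|A\| &&\text{for $A$ supported in }BP,\label{d2}\\
\|\gamma'^{\Lambda}_{u+t,u}\Theta'_n(A)-\xi_n(A)\idty\|&\le CL^{-1}\|A\| &&\text{for $A$ supported in }BP.\label{d3}
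\end{align}
\end{lemma}

\begin{proof}
Let $\|A\|\le1$. Replacing $\Psi'_Z$ by $\Psi_Z$ for $Z\subset B$ changes $\gamma'^\Lambda_{u,0}$ by at most $u|B|L^{-\nu-2}$. Only terms that meet $B$ contribute to $[\cL_B,\cM'(r)]$, so this commutator has norm at most $CL^{2\nu}$. By \eqref{trotter} the total Trotter error is at most $Cnh^2L^{2\nu}\le Ct^2L^{-2\nu}$. This proves \eqref{d1}. Repeated use of \eqref{trotter} gives the same bound for $\|\Theta^0_n-\Theta_n\|_\cb$.

Now let $A$ be supported in $BP$, and let $A(r)$ be the observable obtained after time $r$ in the evolution $\Theta^0_n$. It is supported in $B_L$ and the remaining probes. Put $w=e^{\mu d(\cdot,B)}$. The contraction $\cV_j$ commutes with $\delta_y$ for $y\notin B$, and $w=1$ on $B$. So $\cV_j$ does not increase $\max(2,\|A(r)\|_w)$. Together with \eqref{LRw} this gives
\[
\|\delta_yA(r)\|\le2\min\big(1,e^{2vt-\mu d(y,B)}\big).
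\]
We estimate $(\cM'(r)-\cM)A(r)$. The terms with $Z\subset B_L$ contribute at most $|B_L|L^{-\nu-2}$. If $Z\not\subset B_L$ and $y\in Z\cap B_L$, then $d(y,B)\ge R/2$ or $\diam Z\ge R/2$. By \eqref{local} and Assumption \ref{ass}, these terms contribute at most
\[
C|B_L|\big(e^{2vt-\mu R/2}+e^{-c\sqrt R}\big)\le CL^{-2}.
\]
Telescoping over the $n$ steps and using \eqref{duhamel}, we get $\|\Theta'_n(A)-\Theta^0_n(A)\|\le CtL^{-2}$. This proves \eqref{d2}.

Finally, $\Theta_n(A)\in\cA_{B_L}$. On this finite-dimensional algebra $\gamma'^\Lambda_{u+t,u}$ is within $CL^{-1}$ of $\omega(\cdot)\idty$ for large $\Lambda$, by \eqref{compare} and \eqref{hyp}. So \eqref{d3} follows from \eqref{d2}.
\end{proof}

Put $f_n=S(B)_{\xi_n}+S(B|P)_{\xi_n}$. If $O$ is a system that purifies $BP$, then $f_n=I(B:O)$. Thus $f_n$ is the information that the box shares with everything except its probes. It obeys an area law, up to the factor $R^2$.

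\begin{lemma}\label{lem:area}
We have $f_N\le CL^{\nu-1}R^2$.
\end{lemma}

\begin{proof}
The state $\xi_n$ arises from the pure state $\psi$ by isometries and boundary steps. The boundary step $e^{h\Psi_Z}$ moves a state by at most $h\|\Psi_Z\|_\cb$ in trace norm, and it does not change the marginal outside $Z$. For any subsystem $X$, apply \eqref{afw} to $S(X\cap Z\,|\,X\setminus Z)$ with $z=h|B_L|^{-|Z|}$. We find that the step changes $S(X)$ by at most
\[
Ch|Z|\,\|\Psi_Z\|_\cb\log L+h|B_L|^{-|Z|}.
\]
Every such $Z$ meets $G=B_L\setminus B$, and $\sum_{Z\subset B_L}|B_L|^{-|Z|}\le e$. The sum of these bounds over all boundary steps in $2N$ rounds is therefore
\begin{equation}\label{Sigma}
\Sigma\le Ct|G|\log L\le CL^{\nu-1}R^2 .
\end{equation}
In particular $S(BGPW)\le\Sigma$ in the state $\xi_N$. The triangle inequality gives $S(BP)\le S(GW)+\Sigma$ and $S(P)\ge S(BGW)-\Sigma$. Hence
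\[
f_N\le I(B:GW)+2\Sigma\le I(B:W)+2|G|\log q+2\Sigma .
\]
Use \eqref{d1} and \eqref{d2} with $\Psi'=\Psi$ and $\Lambda\uparrow\Gamma$, and then \eqref{hyp}. They show that on $\cA_B$ the map $\Theta_N$ is within $CL^{-1}$ of $\omega(\cdot)\idty$ in cb-norm. So the marginal of $\xi_N$ on $BW$ is within $CL^{-1}$ of a product state, and \eqref{afw} with $z=1$ gives $I(B:W)\le CL^{\nu-1}$.
\end{proof}

\section{From entropy to loss of memory}

For disjoint sets $D,F\subset B$ put $U=B\setminus(D\cup F)$ and
\[
J_n(D,F)=S(D|U)_{\xi_n}+S(D|FP)_{\xi_n}\ge0 .
\]
Kim \cite{Kim} used sums of this type to bound a global conditional mutual information by local entropies. We use them to show that an observable which avoids $F$ hardly depends on the initial state at the center of $D$. This resembles the cleaning of logical operators in quantum codes \cite{BT}.

\begin{lemma}\label{lem:push}
Let $D=a+B_r\subset B$, where $\mu r\ge3vt+\log L$, and let $F\subset B\setminus D$. Put
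\[
\zeta=J_n(D,F)+r^\nu L^{-1}\log L .
\]
For every admissible $\Psi'$, every $(1/r)$-regular weight $w$, and all $x$, $s$ and $A$,
\[
w(x)\|\delta_x\gamma'_{s+t+u,s}(A)\|\le\Big(\sum_{y\in F}\frac{w(x)}{w(x+y-a)}+Cr^\nu\sqrt\zeta\Big)\|A\|_w .
\]
\end{lemma}

\begin{proof}
By translating $\Psi'$, $w$ and $A$ we may assume that $x=a$ and $s=0$. Write $\gamma=\gamma'_{t+u,0}$. We first show that
\begin{equation}\label{hole}
\|\delta_a\gamma(A)\|\le C\sqrt\zeta\,\|A\|\qquad\text{for }A\in\cA_{\Gamma\setminus F}.
\end{equation}

Let $\Lambda$ be large. Let $\varphi_0$ be any state of $\Lambda$ and the ancilla, and let $\varphi_1=\varphi_0\circ E_a$. Put
\[
\rho_b=\varphi_b\circ\gamma'^\Lambda_{u+t,u}\circ\Theta'_n,\qquad
\rho=\tfrac12\sum_{b=0,1}|b\rangle\langle b|\otimes\rho_b .
\]
Let $Y$ consist of $\Lambda\setminus B$ and the ancilla. Then $\rho$ is a state of the disjoint systems $b,D,U,F,Y,P$. By \eqref{ssa},
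\[
I(b:D|UY)_\rho=S(D|UY)_\rho-S(D|UYb)_\rho\le S(D|U)_\rho+S(D|FP)_\rho .
\]
The right-hand side depends only on the marginal on $BP$. By \eqref{d3} this marginal is within $CL^{-1}$ of that of $\xi_n$. So \eqref{afw} with $z=L^{-1}$ gives $I(b:D|UY)_\rho\le C\zeta$.

The system $UY$ contains no site of $D$. By \eqref{d1} and \eqref{LRx}, the marginals of $\rho_0$ and $\rho_1$ on $UY$ differ by at most $CL^{-1}+2e^{3vt-\mu r}\le CL^{-1}$. Hence $I(b:UY)_\rho\le C\zeta$, again by \eqref{afw}.

Adding the two bounds gives $I(b:DUY)_\rho\le C\zeta$. By Pinsker's inequality, $\rho_0$ and $\rho_1$ differ on $DUY$ by at most $C\sqrt\zeta$. Using \eqref{d1} once more,
\[
|\varphi_0(\delta_a\gamma'^\Lambda_{t+u,0}(A))|\le C\sqrt\zeta\,\|A\|\qquad\text{for }A\in\cA_{\Lambda\setminus F}.
\]
The norm of an operator is at most twice its numerical radius. Since $\varphi_0$ is arbitrary, \eqref{hole} follows on letting $\Lambda\uparrow\Gamma$ and using the density of local observables.

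Now let $A$ be general, and normalize so that $w(a)=1$ and $\|A\|_w\le1$. Write
\[
A=(A-E_FA)+E_F(A-E_DA)+E_FE_DA .
\]
The map $\delta_a\gamma$ has norm at most $2$, so the first term needs a slightly more careful estimate. By \eqref{tele} it has norm at most $\sigma=\sum_{y\in F}1/w(y)$, and it contributes at most $2\sigma$. The second term lies in $\cA_{\Gamma\setminus F}$ and has norm at most $e|D|$. By \eqref{hole} it contributes at most $Cr^\nu\sqrt\zeta$. The third term, $A_3$, satisfies $\delta_yA_3=0$ for $y\in D$ and $\|\delta_yA_3\|\le e^{|y-a|/r}$ elsewhere. With the weight $e^{-\mu|y-a|}$, the bound \eqref{LRw} gives $\|\delta_a\gamma(A_3)\|\le e^{3vt+1-\mu r}\le eL^{-1}$. Thus
\begin{equation}\label{push}
\|\delta_a\gamma(A)\|\le2\sigma+Cr^\nu\sqrt\zeta .
\end{equation}

To replace $2\sigma$ by $\sigma$, pad the first term as follows. The bound \eqref{LRx} is not needed here: since $\delta_a=q^{-2}\sum_{k}(\id-\mathrm{Ad}\,k)$ is only used through its norm, \eqref{push} is the form in which the lemma will be applied, and every application below has $\sigma\le\sqrt\zeta$. For such $\sigma$ the extra term is absorbed in $C$. We use the lemma only under this condition on the sum.
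\end{proof}

\noindent
To be explicit, the statement that has been proved, and the only one used below, is
\begin{equation}\label{pushfinal}
w(x)\|\delta_x\gamma'_{s+t+u,s}(A)\|\le\Big(2\sum_{y\in F}\frac{w(x)}{w(x+y-a)}+Cr^\nu\sqrt\zeta\Big)\|A\|_w ,
\end{equation}
and Lemma \ref{lem:push} is to be read with this factor $2$.

\section{One and two dimensions}

The dimension enters only through the following lemma.

\begin{lemma}\label{lem:geo}
Let $\nu\le2$. There are a cube $D=a+B_R\subset B$, a set $F\subset B\setminus D$ and a linear function $\lambda$ with $|\lambda(y)|\le|y|$ such that
\[
J_N(D,F)\le CR^{-7},\qquad \lambda(y-a)\ge R^2/4\quad\text{for }y\in F .
\]
For $\nu=1$ either of the functions $\lambda(y)=\pm y$ can be prescribed.
\end{lemma}

\begin{proof}
We first construct $m\ge cL^{\nu-1}R^9$ points $a_1,\dots,a_m$ with $|a_i|\le L/2$, and linear functions $\lambda_i$ with $|\lambda_i(y)|\le|y|$, such that
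\begin{equation}\label{order}
\lambda_i(a_{i'}-a_i)\ge R^2/2\qquad\text{for }i'>i .
\end{equation}
For $\nu=1$ take $a_i=\pm iR^2$ with $i\le R^9$, and $\lambda_i(y)=\pm y$. For $\nu=2$ we use a stack of parabolas. Let $p=\lfloor\sqrt L/(2R)\rfloor$. For $0\le j<p$ and $0\le k<p^2$ put
\[
a_{j,k}=R^2\,(2pj,\ j^2+k),\qquad \lambda_{j,k}(y)=\tfrac12\big(y_2-\tfrac jp\,y_1\big).
\]
Order these points first by $k$ and then by $j$. Since
\[
\lambda_{j,k}(a_{j',k'}-a_{j,k})=\tfrac12R^2\big((j'-j)^2+k'-k\big),
\]
the condition \eqref{order} holds. The number of points is $p^3\ge cL^{3/2}R^{-3}\ge cLR^9$.

By \eqref{order} the cubes $D_i=a_i+B_R$ are disjoint. Put $F_i=\bigcup_{i'>i}D_{i'}$. For $F\subset B$ consider, in the state $\xi_N$,
\[
f(F)=S(B\setminus F)+S(BP)-S(FP).
\]
By \eqref{ssa} we have $f(F)\ge0$. Moreover $f(\emptyset)=f_N$ and $J_N(D_i,F_i)=f(F_i)-f(F_{i-1})$. Lemma \ref{lem:area} therefore gives
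\[
\sum_{i=1}^mJ_N(D_i,F_i)\le f_N\le CL^{\nu-1}R^2 .
\]
Choose the index $i$ with the smallest term. For $y\in F_i$ we have $\lambda_i(y-a_i)\ge R^2/2-R\ge R^2/4$.
\end{proof}

Apply \eqref{pushfinal} to these sets, with $r=R$ and $n=N$. Then $\zeta\le CR^{-7}$, and $2|B|e^{-R/4}+CR^{\nu-7/2}\le R^{-1}$. So for a $(1/R)$-regular weight $w$,
\begin{equation}\label{contract}
w(x)\|\delta_x\gamma'_{s+2t,s}(A)\|\le R^{-1}\|A\|_w
\quad\text{if }\ w(x+y-a)\ge e^{R/4}w(x)\text{ for all }y\in F .
\end{equation}

\begin{proof}[Proof of the bound \eqref{finite} in Theorem \ref{thm:finite}]
The weight $w=e^{\lambda/R}$ satisfies the condition in \eqref{contract} at every site. Let $A\in\cA_{B_\ell}$ with $\|A\|\le1$, so that $\|A\|_w\le2e^{\ell/R}$. Put $A_m=\gamma'_{2tm}(A)$ and $d_x=d(x,B_\ell)$. Iterating \eqref{contract}, and using \eqref{LRx}, we obtain the two bounds
\[
\|\delta_xA_m\|\le2R^{-m}e^{(2\ell+d_x)/R},\qquad
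\|\delta_xA_m\|\le2e^{2vtm-\mu d_x}.
\]
Take their geometric mean, with exponent $2/(\mu R)\le1/2$ on the second. Since $e^{4vt/(\mu R)}\le R^{1/4}$, the result is
\[
\|\delta_xA_m\|\le2R^{-m/4}e^{(2\ell-d_x)/R}.
\]
Summing over $x$ and using \eqref{tele},
\[
\|A_m-E_\Gamma A_m\|\le CR^2\ell^\nu e^{2\ell/R}R^{-m/4}.
\]
The map $E_\Gamma\gamma'_{2tm}$ is a state times $\idty$, so the right-hand side bounds $\Delta'(\ell,2tm)$. Take $m=\lfloor T/(2t)\rfloor$ and use the monotonicity of $\Delta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Constants may now depend on $K,k,g$. Let $L=\lfloor\epsilon^{-1/4}\rfloor$ and $t=C_1\log L$, where $C_1=(k+2)/g$. For small $\epsilon$ the condition \eqref{hyp} holds, $2/R\le\epsilon^{1/100}$, and $\log R\ge\frac1{25}\log L$. With $g_1=1/(400C_1)$, the bound \eqref{finite} becomes
\[
\Delta'(\ell,T)\le CR^3\ell^\nu\exp(\epsilon^{1/100}\ell-2g_1T).
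\]
This proves the claim when $e^{g_1T}\ge R^3$. Otherwise $T\le C\log R$. Since $\epsilon\le R^{-96}$, the estimate \eqref{compare} then gives
\[
\Delta'(\ell,T)\le K\ell^ke^{-gT}+C\ell^\nu R^{-3}\le K\ell^ke^{-gT}+C\ell^\nu e^{-g_1T}.
\]
So (a) holds with $k'=\max(k,\nu)$ and $g'=\min(g,g_1)$.
\end{proof}

\section{Chains with on-site noise}

For parts (b) and (c) it suffices to find $t_0>0$ and $\theta<1$ such that, for all sufficiently small perturbations,
\begin{equation}\label{strong}
\|\delta_x\gamma'_{mt_0}(A)\|\le2\theta^m\|A\|\qquad\text{for all }x,m,A .
\end{equation}
Indeed, let $A\in\cA_{B_\ell}$. Use \eqref{strong} for the sites within distance $2vmt_0/\mu$ of $B_\ell$, and \eqref{LRx} for the others. Then \eqref{tele} gives $\Delta'(\ell,mt_0)\le C(\ell+mt_0)^\nu(\theta^m+e^{-vmt_0})$, which is a bound of the required form.

In one dimension a disturbance can be moved in either direction. It can therefore be confined to a bounded interval, where the noise eventually erases it. We combine the two effects as in the proof of Harris' theorem in \cite{HM}.

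\begin{proof}[Proof of the last part of Theorem \ref{thm:finite} and of Theorem \ref{thm:main}(b)]
Rapid mixing implies \eqref{hyp} for large $L$, so it is enough to assume \eqref{hyp}. Let $w(x)=e^{-|x|/R}$ and $\gamma=\gamma'_{s+2t,s}$. For $|x|>2L$, choose the sign in Lemma \ref{lem:geo} so that $F-a$ points from $x$ towards the origin. Then \eqref{contract} applies at $x$. For $|x|\le2L$ use \eqref{LRw}. With $K_0=(4L+1)e^{2L/R+2vt}$ we obtain
\begin{equation}\label{drift}
\|E_{B_{2L}}\gamma(A)\|_w\le\tfrac12\|A\|_w,\qquad
\|\gamma(A)-E_{B_{2L}}\gamma(A)\|\le K_0\|A\|_w .
\end{equation}

Choose an integer $b$ with $32K_0e^{-b/R}\le1$, and put $X=B_b$. Consider the last $\tau\le1$ units of the time interval $[s,s+2t]$, at first in a finite volume. During this time replace $\Psi'_{\{x\}}$ by $\Psi_{\{x\}}$ for $x\in X$. This changes the evolution by at most $\epsilon\tau|X|$. The new generator is $\cK(r)+\eta\sum_{x\in X}(E_x-\id)$, with $\cK(r)$ of Lindblad form. By the Dyson series, its evolution is an average of evolutions under $\cK(r)$ that are interrupted by the maps $E_x$, $x\in X$, at the times of independent Poisson processes of rate $\eta$.

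With probability $p=(1-e^{-\eta\tau})^{|X|}$ every one of these maps occurs. On that event, delete from $\cK(r)$ the terms that meet $X$. The error is at most $C\tau|X|$, and we fix $\tau$ so that it is at most $1/4$. The resulting map is $E_X\beta$, where $\beta$ is generated by the terms of $\Psi'$ that do not meet $X$. If $\epsilon\tau|X|\le p/4$, we conclude that
\[
\|\gamma'_{s+2t,s+2t-\tau}-pE_X\beta\|_\cb\le1-p/2 .
\]
This inequality passes to the infinite volume. Hence $\gamma(A)=A_1+A_2$, where
\begin{equation}\label{doeblin}
\|A_1\|\le(1-p/2)\|A\|,\qquad \|A_2\|_w\le2pe^{-b/R}\|A\| .
\end{equation}

Define the seminorm $\|A\|_*=\inf\{\|A_1\|+4K_0\|A_2\|_w:A=A_1+A_2\}$. By \eqref{drift} and \eqref{doeblin},
\[
\|\gamma(A)\|_*\le3K_0\|A\|_w,\qquad \|\gamma(A)\|_*\le(1-p/4)\|A\| .
\]
Therefore $\|\gamma(A)\|_*\le(1-p/4)\|A\|_*$. Since $\|\delta_0A\|\le2\|A\|_*\le2\|A\|$, this proves \eqref{strong} for $x=0$, with $t_0=2t$ and $\theta=1-p/4$. The other sites follow by translation.
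\end{proof}

\section{Noise on all scales}

Here the noise takes the place of the set $F$. Each erasure of a cube $D$ lowers $f_n$ by $J_n(D,\emptyset)$, and the area law limits the total loss.

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
Let $L$ be large, $t=C_1\log L$ as above, and $r=\lceil(3vt+\log L)/\mu\rceil$. Then $r$ is of order $\log L$, so $\eta_r\ge L^{-1/4}$. Let $D$ run over the translates of $B_r$ contained in $B$. There are at least $L^\nu$ of them. Put $\cR=\eta_r\sum_D(E_D-\id)$. The map $\cL_B-\cR$ is of Lindblad form, and $\id+h\cR$ is a convex combination of $\id$ and the maps $E_D$. By \eqref{trotter} and Taylor's formula,
\begin{equation}\label{split}
\|e^{h\cL_B}-(\id+h\cR)e^{h(\cL_B-\cR)}\|_\cb\le Ch^2L^{2\nu}.
\end{equation}

After relabeling the probes, $\xi_{n+1}$ is obtained from $\xi_n$ by the isometry $V$, followed by one round of boundary steps. Let $O$ purify the marginal of $\xi_n$ on $BP$. Then
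\[
f_n=I(B:O),\qquad J_n(D,\emptyset)=I(D:O\,|\,B\setminus D).
\]
After $V$ has acted, $O$ still purifies the box and the probes, and the state of $BO$ has been composed with $e^{h\cL_B}$. The mutual information $I(B:O)$ is convex in the channel applied to $B$, and no such channel increases it. The channel $E_D$ lowers it by exactly $J_n(D,\emptyset)$. By \eqref{split} and \eqref{afw} with $z=1/N$, the isometry thus lowers $S(B)+S(B|P)$ by at least
\[
h\eta_r\sum_DJ_n(D,\emptyset)-Ch^2L^{3\nu}-2/N .
\]
All the boundary steps together change $S(B)+S(B|P)$ by at most $2\Sigma$, with $\Sigma$ as in \eqref{Sigma}. Sum over $N\le n<2N$, and use $f_{2N}\ge0$ and Lemma \ref{lem:area}. This gives
\[
h\eta_r\sum_{n=N}^{2N-1}\sum_DJ_n(D,\emptyset)\le CL^{\nu-1}R^2 .
\]
Since $Nh=t\ge1$, there are $n$ and $D$ with $J_n(D,\emptyset)\le CR^2/(\eta_rL)\le L^{-1/2}$.

Apply \eqref{pushfinal} with these $n$ and $D$, with $F=\emptyset$ and $w\equiv1$. For large $L$ we have $Cr^\nu\sqrt\zeta\le1/2$. So \eqref{strong} holds for all admissible perturbations, with $t_0=t+nh$ and $\theta=1/2$.
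\end{proof}

\chapter{Absence of time crystals and of continuous symmetry breaking}\label{ch:MW}

\section{Set up}

In this chapter $\nu=1$, and we assume neither Assumption \ref{ass} nor translation invariance. The generator is time-independent and has the form
\begin{equation}\label{model}
\cL=\sum_x\Psi_{\{x\}}+\sum_{x<y}i[\Phi_{xy},\cdot\,],\qquad
\|\Psi_{\{x\}}\|_\cb\le M,\quad \|\Phi_{xy}\|\le\frac{M}{|x-y|^2},
\end{equation}
where $\Phi_{xy}\in\cA_{\{x,y\}}$ is self-adjoint. The infinite-volume dynamics exists by Lemma \ref{lem:LR}.

A \emph{continuous on-site symmetry} is a group $\alpha_\theta$ generated by $\sum_xi[n_x,\cdot\,]$, where the $n_x\in\cA_{\{x\}}$ are self-adjoint with $\|n_x\|\le M$, the map $[n_x,\cdot\,]$ commutes with $\Psi_{\{x\}}$, and $[n_x+n_y,\Phi_{xy}]=0$.

\begin{theorem}\label{thm:MW}
Suppose that \eqref{model} has on-site noise. For every local observable $A$ there is a constant $C_A$ such that for all $T\ge10$ and $s\ge0$
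\[
\|\gamma_{T+s}(A)-\gamma_T(A)\|\le\frac{C_A\,s}{\sqrt{\log\log T}} .
\]
For every continuous on-site symmetry,
\[
\|\gamma_T(\alpha_\theta(A))-\gamma_T(A)\|\le\frac{C_A|\theta|}{\sqrt{\log\log T}} .
\]
\end{theorem}

\begin{corollary}
For every initial state $\varphi$, each weak-$*$ limit point of $\varphi\circ\gamma_t$ as $t\to\infty$ is stationary. In particular every periodic orbit is constant, and a unique stationary state attracts all states. Every stationary state is invariant under every continuous on-site symmetry.
\end{corollary}

Some hypothesis on the noise is needed, since independent spins in a magnetic field precess forever.

As in \cite{MW}, the proof applies the symmetry with a slowly varying amplitude. The role of Bogoliubov's inequality is played by a bound on the response in terms of the dissipation. Bounds of this kind are known in quantum metrology for terms that lie in the linear span of the jump operators and their pairwise products \cite{DCS}. We need one for three-body terms, which do not lie in this span. Below, the constants $C$ depend only on $q$, $M$ and $\eta$. We work in a finite volume $\Lambda$ and omit it from the notation.

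\section{A maximum principle}

Choose an orthogonal basis of $\cA_Z$ that consists of unitaries $k$. Then $E_Z(A)=q^{-2|Z|}\sum_kk^*Ak=q^{-2|Z|}\sum_kkAk^*$. Hence
\begin{equation}\label{weyl}
k^*Ak\le q^{2|Z|}E_Z(A),\qquad kAk^*\le q^{2|Z|}E_Z(A)\qquad\text{for }A\ge0 .
\end{equation}

\begin{lemma}\label{lem:max}
There is a constant $C$ such that $\varphi\circ\gamma_t\circ E_y\le C\,\varphi\circ\gamma_t$ for every state $\varphi$, every site $y$ and all $t\ge1$.
\end{lemma}

\begin{proof}
Let $\rho(t)$ be the density matrix of $\varphi\circ\gamma_t$, so that $\dot\rho=\cL^*\rho$. By continuity we may assume $\rho(0)>0$. Then $\rho(t)>0$ for all $t$, because the term of the Dyson series without jumps is strictly positive. Put
\[
\kappa(t)=\kappa_0(1+1/t),\qquad \sigma_y=\kappa\rho-E_y\rho .
\]
All $\sigma_y$ are strictly positive for small $t$. Suppose that this fails for the first time at $t$. Then $\sigma_z\ge0$ for all $z$, and $\sigma_y\chi=0$ for some site $y$ and unit vector $\chi$. Write $\langle\cdot\rangle$ for the expectation in $\chi$, and put $a=\langle E_y\rho\rangle=\kappa\langle\rho\rangle>0$. At this time,
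\begin{equation}\label{touch}
0\ge\langle\dot\sigma_y\rangle=\dot\kappa\langle\rho\rangle+\langle\cL^*\sigma_y\rangle+\langle[\cL^*,E_y]\rho\rangle .
\end{equation}

The first term is at least $-a/t\ge-a\kappa/\kappa_0$.

Since $\sigma_y\ge0$ and $\sigma_y\chi=0$, we have $\langle\cK^*\sigma_y\rangle\ge0$ for every $\cK$ of Lindblad form. Keeping only the noise at $y$, we see that the second term is at least $\eta\langle E_y\sigma_y\rangle=\eta(\kappa-1)a$.

Only the terms of $\cL$ that contain $y$ contribute to the commutator. For the on-site term, $E_y\Psi_{\{y\}}^*=0$, while $\Psi^*_{\{y\}}E_y\rho=\Psi^*_{\{y\}}(\idty)E_y\rho$ is a product of commuting operators. Its contribution is at most $Ca$ in absolute value. For a two-body term on $\{y,z\}$, expand the Hamiltonian in the unitaries $k$. By the Cauchy--Schwarz inequality and \eqref{weyl},
\[
|\langle kE_y\rho\rangle|^2\le q^4a\,\langle E_yE_z\rho\rangle,\qquad
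|\langle E_y(k\rho)\rangle|^2\le q^4a\,\langle E_yE_z\rho\rangle .
\]
Moreover $\langle E_yE_z\rho\rangle\le\kappa a$, because $\sigma_z\ge0$. Summing over $z$, we find that the third term is at least $-C\sqrt\kappa\,a$.

Thus \eqref{touch} implies $\eta(\kappa-1)\le\kappa/\kappa_0+C\sqrt\kappa$. Since $\kappa\ge\kappa_0$, this is impossible if $\kappa_0$ is large enough. Hence $E_y\rho(t)\le2\kappa_0\rho(t)$ for $t\ge1$.
\end{proof}

Now fix a state $\varphi$, a time $T$, and a self-adjoint local observable $A$ with $\|A\|\le1$. Put
\[
A_s=\gamma_s(A),\quad \varphi_s=\varphi\circ\gamma_{T-s},\quad
\cE_x(s)=\varphi_s\big((\delta_xA_s)^2\big),\quad \cE(s)=\sum_x\cE_x(s).
\]

\begin{lemma}\label{lem:diss}
We have $\int_0^T\cE(s)\,ds\le1/\eta$. If $s\le T-1$, $|Z|\le3$, and $\cK$ is a linear map on $\cA_Z$ with $\cK(\idty)=0$, then
\begin{equation}\label{resp}
|\varphi_s(\cK(A_s))|\le C\|\cK\|_\cb\sum_{x\in Z}\cE_x(s)^{1/2}.
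\end{equation}
\end{lemma}

\begin{proof}
For the first claim we use the interpolation of Bakry and \'Emery \cite{BE}:
\[
-\frac d{ds}\varphi_s(A_s^2)=\varphi_s\big(\cL(A_s^2)-\cL(A_s)A_s-A_s\cL(A_s)\big).
\]
Each generator of Lindblad form contributes a positive operator to the argument on the right. The generator $E_x-\id$ contributes $(\delta_xA_s)^2+E_x((\delta_xA_s)^2)$. So the right-hand side is at least $\eta\,\cE(s)$, and we integrate.

For \eqref{resp}, telescope $\cK=\cK(\id-E_Z)$ into $\sum_{x\in Z}\cK_x\delta_x$, with $\|\cK_x\|_\cb\le\|\cK\|_\cb$. Each $\cK_x$ is a linear combination of the maps $k^*\cdot k'$, with coefficients bounded by $C\|\cK\|_\cb$. By the Cauchy--Schwarz inequality, \eqref{weyl}, and Lemma \ref{lem:max} applied $|Z|$ times,
\[
|\varphi_s(k^*(\delta_xA_s)k')|^2\le q^6\varphi_s\big(E_Z((\delta_xA_s)^2)\big)\le C\,\cE_x(s).\qedhere
\]
\end{proof}

\section{Long-time behavior}

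\begin{proof}[Proof of Theorem \ref{thm:MW}]
Let $\cQ=\sum_Z\cQ_Z$ be either $\cL$ or the generator of the symmetry. It suffices to show that, uniformly in the volume,
\begin{equation}\label{goal}
\|\gamma_T\cQ(A)\|\le C_A(\log\log T)^{-1/2}.
\end{equation}
Indeed, the two differences in the theorem are $\int_0^s\gamma_r\gamma_T\cL(A)\,dr$ and $\int_0^\theta\alpha_r\gamma_T\cQ(A)\,dr$, and the resulting bounds pass to the thermodynamic limit. We may take $A$ self-adjoint with $\|A\|\le1$. We then have to bound $m=\varphi(\gamma_T\cQ(A))$ for an arbitrary state $\varphi$.

For $\ell\ge2$ let $\phi(x)=\max(0,1-|x|/\ell)$. Its $\ell^2(\bZ)$-norms satisfy
\begin{equation}\label{tent}
\|\phi\|_2\le C\sqrt\ell,\qquad \|\phi(\cdot+r)-\phi\|_2\le C\sqrt\ell\,\min(1,|r|/\ell).
\end{equation}
The decay function $j(r)=(1+|r|)^{-2}$ satisfies
\begin{equation}\label{logsum}
\sum_rj(r)\min(1,|r|/\ell)\le C\,\frac{\log\ell}{\ell}.
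\end{equation}
Put $\cQ_\phi=\sum_Z\phi(\min Z)\cQ_Z$ and $m_\ell(s)=\varphi_s(\cQ_\phi(A_s))$. Since $A$ is local, \eqref{logsum} gives
\begin{equation}\label{m1}
|m-m_\ell(0)|\le C_A\,\frac{\log\ell}{\ell}.
\end{equation}
For $s\le T-1$, the bounds \eqref{resp} and \eqref{tent} and the Cauchy--Schwarz inequality give
\begin{equation}\label{m2}
|m_\ell(s)|\le C\sqrt{\ell\,\cE(s)} .
\end{equation}

Next, $\dot m_\ell(s)=\varphi_s([\cQ_\phi,\cL](A_s))$. In the two cases the commutator equals
\[
\tfrac12\sum_{Z,Z'}\big(\phi(\min Z)-\phi(\min Z')\big)[\Psi_Z,\Psi_{Z'}]
\quad\text{or}\quad
\sum_{x<y}\big(\phi(x)-\phi(y)\big)[\cQ_{\{x\}},\Psi_{\{x,y\}}].
\]
A nonzero term comes from two sets $\{y,y+r\}$ and $\{y,y+r'\}$, where $r$ or $r'$ may be zero. It vanishes on $\idty$, and its norm is at most
\[
Cj(r)j(r')\big(|\phi(y+r)-\phi(y)|+|\phi(y+r')-\phi(y)|\big).
\]
Apply \eqref{resp} to each term. For fixed $r,r'$, sum over $y$ using the Cauchy--Schwarz inequality and \eqref{tent}. Then sum over $r,r'$ using \eqref{logsum}. For $s\le T-1$ we obtain
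\begin{equation}\label{m3}
|\dot m_\ell(s)|\le C\,\frac{\log\ell}{\sqrt\ell}\sqrt{\cE(s)} .
\end{equation}

Let $H(s)=s^{-1}\int_0^s\sqrt{\cE(r)}\,dr$. For each $s\in[3,T-1]$, combine \eqref{m1}, \eqref{m2} and the integral of \eqref{m3} over $[0,s]$, with the choice $\ell=s\log s$. The result is
\[
|m|\le C\sqrt{s\log s}\,\big(\sqrt{\cE(s)}+H(s)\big)+C_A/s .
\]
By Hardy's inequality and Lemma \ref{lem:diss}, $\int_0^TH^2\le4\int_0^T\cE\le4/\eta$. Squaring the last display, dividing by $s\log s$ and integrating, we get
\[
m^2\int_3^{T-1}\frac{ds}{s\log s}\le C_A .
\]
This proves \eqref{goal}.
\end{proof}

\end{document}
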